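\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Riem}{\operatorname{Riem}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\stepheader}[1]{\par\vspace{1em}\noindent\textbf{#1}\\*[.2em]}

\begin{document}

\title[Time delay rigidity and lightlike scattering rigidity]{Time delay rigidity and lightlike scattering rigidity of smooth Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth solution of the vacuum Einstein equations is determined, among all spacetimes satisfying the null energy condition, by its Cauchy data on a timelike boundary and the entry and exit directions of unbroken light rays. This holds in regions foliated by strictly null-convex hypersurfaces, in every dimension $n\geq3$, and also in the presence of electromagnetic or scalar fields. No analyticity, symmetry or closeness is assumed, and the matter in the second spacetime need not obey any field equation.

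The result follows from a local comparison theorem for arbitrary smooth Lorentzian metrics. If two metrics have the same Cauchy data on a strictly null-convex boundary and the second has at least the null Ricci curvature of the first, then either they are isometric near the boundary or the second carries a strictly faster signal between two boundary points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Imagine a region of spacetime enclosed by a wall. Observers on the wall measure its geometry, shine light into the region, and record where the light comes out. Suppose that all their measurements agree with the predictions of some solution of the vacuum Einstein equations. Must the region be that solution, or could it contain matter whose lensing effects cancel? This is a form of the ``scattering rigidity'' problem for light rays.

Larsson~\cite{Larsson} obtained rigidity theorems for large classes of smooth Lorentzian manifolds by letting the geodesics change direction once, as Kurylev, Lassas, and Uhlmann~\cite{KLU} had done in Riemannian signature. A breakpoint marks a point of the interior, and the proofs rely on this. Unbroken geodesics mark no points. In Riemannian signature they nevertheless determine a smooth metric near a strictly convex boundary point. This is due to Stefanov, Uhlmann, and Vasy~\cite{SUV} in dimension at least three, and to Stefanov~\cite{StefanovSurfaces} for surfaces.

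The Lorentzian problem with unbroken geodesics has a further difficulty: a light ray is never orthogonal to a timelike vector, so light rays are almost blind to rapid oscillations in time. The uniqueness results we know of concern special classes of metrics. Comparisons with flat metrics are made in~\cite{ADH} and~\cite{ORS}; see also~\cite{PW}. Stationary metrics are treated in~\cite{UYZ} and~\cite{StefanovStationary}, and real-analytic ones in~\cite{LOY}, \cite{StefanovAnalytic}, and~\cite{YZ}. The closest of these to our setting is~\cite{StefanovAnalytic}. There the light rays near a convex direction determine the Taylor series of the metric at the boundary up to the natural gauge, which gives local rigidity of analytic metrics. A general vacuum spacetime contains gravitational waves, and is neither stationary nor analytic.

We will use an energy condition in place of these assumptions. Energy conditions were related to travel times of light by Penrose, Sorkin, and Woolgar~\cite{PSW} and by Gao and Wald~\cite{GW}, and a corresponding rigidity statement is Galloway's null splitting theorem~\cite{Galloway}. Those arguments use focusing along complete light rays. Ours use only short rays, and the metric we compare with can have arbitrary curvature.

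\subsection{Main results}
Our first main result is Theorem~\ref{thm:local}, on what we call ``time delay rigidity''. Take two smooth Lorentzian metrics with the same first and second fundamental forms along a strictly null-convex timelike boundary, and identify them along the normal geodesics. Suppose that the second has at least the Ricci curvature of the first in lightlike directions. Suppose also that it never carries a signal faster than a short light ray of the first. The theorem says that the two metrics are then isometric near the boundary. Both hypotheses are inequalities, and neither metric has to solve an equation.

Our second main result is Theorem~\ref{thm:global}, on lightlike scattering rigidity. When the first metric is Einstein, the curvature hypothesis is exactly the null energy condition for the second. It then no longer refers to an identification, and the local result can be iterated. We conclude that Cauchy data and unbroken light rays determine a smooth Einstein spacetime, among all spacetimes satisfying the null energy condition, throughout a region foliated by strictly null-convex hypersurfaces. The topology of the second spacetime is not assumed to be known, and the conclusion includes the conformal factor. The same holds for Einstein--Maxwell and Einstein--scalar spacetimes, compared with spacetimes that contain, besides those fields, arbitrary ``dark matter'' satisfying the null energy condition. For Schwarzschild the result reaches all the way in to the photon sphere.

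We do not settle scattering rigidity for arbitrary pairs of smooth metrics. The sign condition on the curvature and the convexity are both used in an essential way.

\subsection{Positivity in place of analyticity}
Let $x$ measure depth below the boundary, let $f$ be the difference of the metrics, and let $\rho$ be the difference of their trace-free Ricci tensors. Averaging over light rays gives access to integrals $\int e^{-\tau x}c\,f$, where $\tau$ is large and $c$ varies slowly. In general such integrals say very little about a smooth function. For a function with a sign, however, they give its weighted $L^1$ norm.

We therefore construct a positive superposition $S$ of light rays such that $\Box S$ is, up to terms two orders lower, again a positive superposition of light rays. Since $\rho$ is roughly $-\frac12\Box f$, the two hypotheses give opposite signs to $\int\langle S,\rho\rangle$. This bounds the weighted $L^1$ norm of $\rho$ by error terms involving $f$.

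To bound $f$ by $\rho$ in return, we couple a wave equation for the curvature to transport equations for a frame. This device comes from work of Alexakis~\cite{Alexakis} and of Ionescu and Klainerman~\cite{IK} on unique continuation for vacuum metrics. Here the system has an unknown source which is controlled only in $L^1$, so we apply H\"ormander's Carleman estimate~\cite{Hormander} in Sobolev spaces of negative order. The nonlinear terms are handled by comparing the weights with parameters $\tau$ and $2\tau/3$. The passage from the local to the global result by a convex foliation follows the idea of~\cite{SUV}.

\section{Time delay rigidity}\label{sec:local}
All manifolds have dimension $n\geq3$, metrics have signature $(-,+,\dots,+)$, and everything is smooth up to the boundary. We write $\Box=\nabla^a\nabla_a$. Manifolds and metrics are extended slightly past the boundary when convenient. We begin with the known matter fields. A reader interested only in pure geometry may omit $\Psi$ throughout and take $D=\Ric$.

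\begin{defn}
A \emph{matter model} consists of a finite list of tensor types and two smooth Lorentz-equivariant maps $\Phi$ and $\cT$, the second with values in symmetric $2$-tensors. A \emph{spacetime} $(M,g,\Psi)$ is a Lorentzian manifold with boundary, together with a list $\Psi$ of tensor fields of the given types which satisfies
\[\Box\Psi=\Phi(\Psi,\nabla\Psi,\Riem).\]
Its \emph{dark tensor} is $D=\Ric-\cT(\Psi)$.
\end{defn}

We fix a matter model. If the list is empty and $\cT=0$, then every Lorentzian manifold with boundary is a spacetime. In that case $D(\ell,\ell)=0$ for all lightlike $\ell$ means that $g$ is Einstein, and $D(\ell,\ell)\geq0$ is the null energy condition. A Maxwell field $F$ fits the definition with $\cT_{ab}=2F_{ac}F_b{}^c$. A scalar field solving $\Box\phi=P'(\phi)$ fits it with $\Psi=(\phi,d\phi)$ and $\cT=d\phi\otimes d\phi$. In each case $D(\ell,\ell)$ is the null energy not accounted for by $\Psi$.

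\begin{defn}
Let $\Sigma\subseteq\partial M$ be open and timelike, and let $r$ be arc length along the inward normal geodesics. We call $\Sigma$ \emph{strictly null-convex} if $\nabla^2r(\ell,\ell)<0$ for all lightlike $\ell$ tangent to $\Sigma$.

An isometry $\iota\colon\Sigma\to\Sigma'$ onto an open subset of $\partial M'$ gives a bundle isometry $I\colon TM|_\Sigma\to TM'|_{\Sigma'}$ which extends $d\iota$ and matches the inward normals. We say that $\iota$ \emph{identifies the Cauchy data} if $I$ matches the second fundamental forms and carries $\Psi,\nabla\Psi$ to $\Psi',\nabla'\Psi'$.
\end{defn}

The normal exponential maps extend $\iota$ to a diffeomorphism $\hat\iota$ near each point of $\Sigma$. Parallel transport along the normal geodesics extends $I$ to linear isometries $T_qM\to T_{\hat\iota(q)}M'$, which we also call $I$.

\begin{defn}
A \emph{chord} is a lightlike geodesic segment which meets the boundary exactly at its two endpoints. We say that $M'$ has \emph{no time advance near $p\in\Sigma$} if there are neighborhoods $O\subseteq M$ of $p$ and $O'\subseteq M'$ of $\iota(p)$ with the following property: if a chord in $O$ has endpoints $q_0$ and $q_1$, then no timelike geodesic in $O'$ joins $\iota(q_0)$ and $\iota(q_1)$.
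\end{defn}

For the next three lemmas, suppose that $\Sigma$ is strictly null-convex and that $\iota$ identifies the Cauchy data. Fix $p\in\Sigma$ and identify the manifolds near $p$ by $\hat\iota$. We use boundary normal coordinates $(r,y)$ centered at $p$, where $t=y^1$ has timelike gradient. Then
\[f=g'-g=O(r^2),\qquad f(\partial_r,\cdot\,)=0.\]
Let $\cC=\nabla'-\nabla$. Let $\cL_p$ be the compact set of lightlike $\ell\in T_p\Sigma$ with $dt(\ell)=1$. Norms $|\cdot|$ are Euclidean norms of components, and $\langle\cdot,\cdot\rangle$ denotes contraction.

The first lemma turns the absence of time advance into a lower bound for integrals of $f$.

\begin{lem}\label{lem:chord}
Suppose that $M'$ has no time advance near $p$. Every chord $\gamma\colon[0,T]\to M$ whose velocity stays sufficiently close to $\cL_p$ satisfies
\[\int_0^Tf(\dot\gamma,\dot\gamma)\,ds\geq-CE(\gamma),\qquad\text{where }E(\gamma)=T^3\max|\cC(\dot\gamma,\dot\gamma)|^2.\]
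\end{lem}
\begin{proof}
Let $\alpha(s)=\gamma(Ts)$, and let $\beta\colon[0,1]\to\R^n$ be the short $g'$-geodesic with the same endpoints. Both have speed comparable to $T$, and their velocities differ by $O(T^2)$. By strict null-convexity $r\circ\beta$ is concave, so $\beta$ lies in $M'$. Hence $\beta$ is not timelike.

The difference $w=\alpha-\beta$ vanishes at both ends and satisfies
\[\ddot w=\cC(\dot\alpha,\dot\alpha)+O(T|\dot w|+T^2|w|).\]
As $T$ is small, $\|w\|_{C^1}\leq C\max|\cC(\dot\alpha,\dot\alpha)|$. Since $\alpha$ is $g$-lightlike and $\beta$ is a critical point of the $g'$-energy,
\[\int_0^1f(\dot\alpha,\dot\alpha)=\int_0^1g'(\dot\alpha,\dot\alpha)=\int_0^1g'(\dot\beta,\dot\beta)+O(\|w\|_{C^1}^2)\geq-C\|w\|_{C^1}^2.\]
Returning to the parameter of $\gamma$ gives the claim.
\end{proof}

Choose a $g$-orthonormal frame $e_1,\dots,e_n=\partial_r$ which is parallel along the normal geodesics, and let $e_a'=Ie_a$. Define $\Gamma_{ab}{}^c$ by $\nabla_{e_a}e_b=\Gamma_{ab}{}^ce_c$, and define $\Gamma'$ likewise. For corresponding tensors $A$ and $A'$, let $[A]$ be the components of $A'$ in the frame $e'$ minus those of $A$ in the frame $e$. Put
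\[B=(e_a'^\mu-e_a^\mu),\qquad U=(B,\Gamma'-\Gamma),\qquad Q=([\Riem],[\Psi],[\nabla\Psi]),\]
and let $\rho$ be the trace-free part of $[D]$. We view $\rho$ as a tensor by means of $e$. The symbol $L_j$ stands for any linear differential operator of order at most $j$ with smooth coefficients, which may depend on both spacetimes. For instance $f=L_0B$.

\begin{lem}\label{lem:system}
With $\Box$ acting on each component as a scalar,
\begin{align}
\Box Q&=L_1Q+L_1U+L_2\rho,&\partial_rU&=L_0Q+L_0U,\label{eq:system}\\
\Box[\Psi]&=L_1[\Psi]+L_1U+L_0[\Riem],&\partial_rB&=L_0U.\label{eq:refined}
\end{align}
\end{lem}
\begin{proof}
Since $\nabla_{\partial_r}e_a=0$, we have
\[\partial_re_a^\mu=-\Gamma_{an}{}^ce_c^\mu,\qquad
\partial_r\Gamma_{ab}{}^c=(R(e_n,e_a)e_b)^c-\Gamma_{an}{}^d\Gamma_{db}{}^c.\]
Subtracting these from their primed versions gives the two transport equations.

Writing out covariant derivatives in the frames shows that, for any tensor $A$,
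\[[\nabla A]=L_1[A]+L_0U,\qquad[\Box A]=\Box[A]+L_1[A]+L_1U.\]
The equation for $[\Psi]$ follows from these rules and the mean value theorem applied to $\Phi$. Let $*$ denote a sum of contractions. The identity
\[\Box\nabla\Psi=\nabla(\Phi(\Psi,\nabla\Psi,\Riem))+\Riem*\nabla\Psi+\nabla\Riem*\Psi\]
gives $\Box[\nabla\Psi]=L_1Q+L_1U$.

By the second Bianchi identity, $\Box\Riem$ is a linear function of $\nabla^2\Ric$ plus $\Riem*\Riem$. Since $n\geq3$, the contracted Bianchi identity expresses $\nabla\Ric$ linearly through the derivative of the trace-free part of $\Ric=D+\cT(\Psi)$. Now $\nabla(\cT(\Psi))$ is a smooth function of $\Psi$ and $\nabla\Psi$, so $[\nabla\Ric]=L_1\rho+L_0Q+L_0U$. Hence $[\nabla^2\Ric]=L_2\rho+L_1Q+L_1U$, which completes the proof.
\end{proof}

We measure depth by the function
\[x=r-\lambda r^2+\delta|y|^2,\]
with $\lambda,\delta>0$ as in Lemma~\ref{lem:carleman}. Near $p$ it has spacelike gradient and is strictly concave along lightlike geodesics. Where $r\geq0$ it is comparable to $r+|y|^2$.

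We label light rays by their deepest points. For a neighborhood $V$ of $p$ in the extended manifold, let $\cL$ be the set of lightlike $\ell$ based in $V$ with $dt(\ell)=1$ and $dx(\ell)=0$. This is a bundle over $V$ with fiber $S^{n-3}$, and we give it a smooth positive measure $d\ell$. Let $\gamma_\ell$ be the $g$-geodesic with initial velocity $\ell$, and let $x(\ell)$ be the value of $x$ at the base point of $\ell$.

By concavity of $x$, the geodesic flow is transverse to $\cL$ in the bundle of lightlike directions. Choosing first $s_0$ and then $V$ small, we arrange the following.
\begin{itemize}
\item The map $(\ell,s)\mapsto\R\dot\gamma_\ell(s)$ is a diffeomorphism from $\cL\times(-s_0,s_0)$ onto a small neighborhood of $\cL_p$ in that bundle.
\item We have $\gamma_\ell(s)\notin V$ for $s_0/2\leq|s|\leq s_0$.
\item The function $r\circ\gamma_\ell$ is strictly concave on $[-s_0,s_0]$.
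\end{itemize}
Fix $\epsilon>0$ so small that $K=\{r\geq0,\ x\leq2\epsilon\}$ is a compact subset of $V$. Fix a nonnegative $a\in C_c^\infty(V)$ with $a=1$ near $K$, and view it as a function on $\cL$.

For $b\in C_c^\infty(\cL)$ and $\tau\geq1$, define a symmetric tensor field $S_b$ on $V$ by
\begin{equation}\label{eq:Sb}
\int\langle S_b,h\rangle\,d\mathrm{vol}_g=\tau^{1/2}\int_{\cL}b(\ell)e^{-\tau x(\ell)}\int_{-s_0}^{s_0}h(\dot\gamma_\ell,\dot\gamma_\ell)\,ds\,d\ell
\end{equation}
for all continuous symmetric $h$ with compact support in $V$. We write $O_\infty(\tau^j)$ for $\tau^j$ times a family which is bounded in $C^\infty$ near $K$. From now on $\tau$ is large, and constants are independent of $\tau$.

\begin{lem}\label{lem:test}
The field $S=S_a$ is smooth, trace-free, and divergence-free, and $S=e^{-\tau x}O_\infty(1)$. It has the following two properties.
\begin{enumerate}
\item If $h$ is a trace-free symmetric form at a point of $K$ which is nonnegative on lightlike vectors, then $\langle S,h\rangle\geq c\tau^{-1}e^{-\tau x}|h|$, where $c>0$.
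\item There are $b=b_\tau\in C_c^\infty(\cL)$ with $0\leq b\leq Ca$ such that
\[\Box S=\tau^2S_b+e^{-\tau x}O_\infty(1).\]
\end{enumerate}
\end{lem}
\begin{proof}
Every $S_b$ is trace-free and divergence-free, because the inner integral in~\eqref{eq:Sb} vanishes when $h$ is a multiple of $g$ or the symmetrized derivative of a one-form with compact support in $V$.

Change variables in~\eqref{eq:Sb} from $(\ell,s)$ to the point $q=\gamma_\ell(s)$ and the direction $v$ of $\dot\gamma_\ell(s)$, normalized by $dt(v)=1$. Since $\ker dx$ is timelike, it is transverse to the light cone. We may thus use $u=dx(v)$ and a point of $S^{n-3}$ as coordinates for $v$. Both $u$ and $s$ are defining functions of $\cL$, so
\[x(\ell)-x(q)=\kappa u^2\]
with $\kappa$ smooth and positive. Therefore $e^{\tau x}S_b(q)$ is the integral of $\tau^{1/2}e^{-\tau\kappa u^2}b(\ell)\,v\otimes v$ against a smooth positive density. Laplace's method with parameters gives
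\begin{equation}\label{eq:laplace}
e^{\tau x}S_b=A_b+O_\infty(\tau^{-1}),\qquad A_b(q)=\int_{\cL_q}b(\ell)\,\ell\otimes\ell\,d\omega_q(\ell),
\end{equation}
where $d\omega_q$ is a smooth positive measure on the fiber $\cL_q$. This is uniform for $b$ in bounded subsets of $C_c^\infty(\cL)$.

To prove (1), use an orthonormal frame at $q$ whose last vector is parallel to $\nabla x$, and write lightlike directions as $v=(1,\omega)$ with $\omega\in S^{n-2}$. Let $P(\sigma)$ be the average of $h(v,v)$ over those $\omega$ whose last coordinate is $\sigma$. This is a polynomial of degree at most two which is nonnegative on $[-1,1]$. Keeping only the directions with $|\sigma|\leq\tau^{-1/2}$, we get
\[e^{\tau x}\langle S,h\rangle\geq c\tau^{1/2}\int_{|\sigma|\leq\tau^{-1/2}}P\,d\sigma\geq c'\tau^{-1}\max_{[-1,1]}P\geq c''\tau^{-1}\int_{S^{n-2}}|h(v,v)|.\]
The last integral is a norm on trace-free forms, so (1) follows.

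To prove (2), let $b_0=g(\nabla x,\nabla x)a$. By~\eqref{eq:laplace},
\[\Box S-\tau^2S_{b_0}=\tau e^{-\tau x}H,\qquad H=O_\infty(1),\]
and $H$ is trace-free. Since $\dv S=0$, the divergence of the left side is $\Riem*\nabla S+\nabla\Riem*S=e^{-\tau x}O_\infty(\tau)$. The divergence of the right side is $e^{-\tau x}(-\tau^2H(dx,\cdot\,)+\tau\dv H)$. Hence $H(dx,\cdot\,)=O_\infty(\tau^{-1})$. So $H$ differs by $O_\infty(\tau^{-1})$ from a trace-free tensor $H_0$ tangent to $\ker dx$.

The tensors $\ell\otimes\ell$ with $\ell\in\cL_q$ span the trace-free symmetric tensors on the Lorentzian space $\ker dx$. Consequently $b\mapsto A_b$ restricts to a bundle isomorphism from trace-free quadratic forms on $\ker dx$ to these tensors. This gives a $C^\infty$-bounded family $b_1$ with $A_{b_1}=H_0$. By~\eqref{eq:laplace} the function $b=b_0+\tau^{-1}ab_1$ satisfies the identity in (2), and $0\leq b\leq Ca$ for large $\tau$.
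\end{proof}

Before stating the theorem we show that the curvature inequality and the Cauchy data do not by themselves force the metrics to agree, and that light rays cannot replace the second fundamental form.

\begin{example}
Let $R_0>3m>0$. Let $\mathfrak m(R)$ be smooth, equal to $m$ for $R\geq R_0$, and with positive derivative for $R<R_0$. Near $R=R_0$ consider
\[g'=-N^2dt^2+\frac{dR^2}{1-2\mathfrak m/R}+R^2g_{S^2},\qquad\frac{d\log N}{dR}=\frac{\mathfrak m}{R(R-2\mathfrak m)},\]
with $N(R_0)^2=1-2m/R_0$. For $R<R_0$ this static cluster has positive density, positive tangential pressure, and zero radial pressure, so it satisfies the null energy condition. It agrees with Schwarzschild to infinite order along the strictly null-convex boundary of $\{R\leq R_0\}$, but it is not a vacuum.

Next let $g$ be any Einstein metric with strictly null-convex boundary, and let $g'=u^{-2}g$ with $u=1-r+\lambda r^2$. The two metrics have the same chords and induce the same metric on the boundary. For large $\lambda$ we have $\Ric'(\ell,\ell)=(n-2)u^{-1}\nabla^2u(\ell,\ell)>0$ for lightlike $\ell$ near $p$.
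\end{example}

\begin{thm}\label{thm:local}
Let $(M,g,\Psi)$ and $(M',g',\Psi')$ be spacetimes of dimension $n\geq3$. Let $\Sigma\subseteq\partial M$ be open, timelike, and strictly null-convex, let $\iota\colon\Sigma\to\Sigma'$ identify the Cauchy data, and let $p\in\Sigma$. Suppose that
\begin{itemize}
\item $D'(I\ell,I\ell)\geq D(\ell,\ell)$ for all lightlike $\ell$ based near $p$, and
\item $M'$ has no time advance near $p$.
\end{itemize}
Then, near $p$, the map $\hat\iota$ is an isometry which carries $\Psi$ to $\Psi'$.

In other words, null energy cannot be added behind a strictly null-convex boundary with fixed Cauchy data without making some signal arrive strictly earlier.
\end{thm}

\begin{proof}
The first hypothesis says that $\rho(\ell,\ell)\geq0$ for lightlike $\ell$. Let $\theta\geq0$ be a smooth function of $x$ which is $1$ for $x\leq\epsilon$ and $0$ for $x\geq2\epsilon$. Unmarked integrals are over $K$, with respect to the volume of $g$. The quantity we will estimate is
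\[m(\tau)=\int\theta e^{-\tau x}|\rho|.\]
There are five steps. We first bound $m$ by error terms, and use this to show that $f$ vanishes to infinite order at the boundary. We then bound the linear error terms, bound the quadratic ones, and conclude that $m$ decays exponentially along a sequence.

\stepheader{Step 1: The two hypotheses have opposite signs.}
Let $Z=(B,[\Psi])$. Modulo a multiple of $g$ we have $\rho=\Ric'-\Ric+L_0Z$. The formula for the variation of the Ricci tensor therefore gives, modulo a multiple of $g$,
\begin{equation}\label{eq:ricci}
\rho=-\tfrac12\Box f-\tfrac12\nabla^2\tr f+\operatorname{sym}\nabla\dv f+L_0Z+O(|f||\nabla^2f|+|\nabla f|^2).
\end{equation}
Pair this with $\theta S$ and integrate by parts. There are no boundary terms, since $f=O(r^2)$. Terms in which $\theta$ is differentiated are $O(\tau^2e^{-\epsilon\tau})$. Apart from such terms, the second and third terms of~\eqref{eq:ricci} contribute nothing, since $\dv S=0$. By Lemma~\ref{lem:test}(2) the first term contributes
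\[-\tfrac12\tau^2\int\langle S_b,\theta f\rangle+\int\theta e^{-\tau x}\langle O_\infty(1),f\rangle.\]

We evaluate the first of these integrals by~\eqref{eq:Sb}, with $h=\theta f$ for $r\geq0$ and $h=0$ for $r<0$. Rays with $x(\ell)>\epsilon$ give an exponentially small error. If $x(\ell)\leq\epsilon$, then $\theta=1$ along $\gamma_\ell$, and the part of $\gamma_\ell$ where $r\geq0$ is a chord, a point, or empty. Let $E(\ell)$ be the quantity in Lemma~\ref{lem:chord} for this chord, and let it be zero in the other cases. Since $b\geq0$, that lemma bounds $-\int\langle S_b,\theta f\rangle$ from above. On the other hand Lemma~\ref{lem:test}(1) bounds $\int\theta\langle S,\rho\rangle$ from below. Together these give
\begin{equation}\label{eq:main}
\begin{split}
c\tau^{-1}m(\tau)\leq{}&\Big|\int\theta e^{-\tau x}c_\tau\cdot Z\Big|+\int\theta e^{-\tau x}(|f||\nabla^2f|+|\nabla f|^2)\\
&+\tau^{5/2}\int_{x(\ell)\leq\epsilon}a\,e^{-\tau x(\ell)}E(\ell)\,d\ell+\tau^3e^{-\epsilon\tau},
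\end{split}
\end{equation}
where $c>0$ and $c_\tau=O_\infty(1)$.

\stepheader{Step 2: $f$ vanishes to infinite order at the boundary.}
Suppose that $f=O(r^k)$ near $p$, where $k\geq2$. The parallel transport equations give $B=O(r^k)$, so $U=O(r^{k-1})$ and $[\Riem]=O(r^{k-2})$. The Cauchy data gives $[\Psi]=O(r^2)$. If $[\Psi]=O(r^j)$ with $2\leq j<k$, then~\eqref{eq:refined} gives $\partial_r^2[\Psi]=O(r^{j-1})$, and so $[\Psi]=O(r^{j+1})$. Hence $Z=O(r^k)$.

Assume that $f$ does not vanish to infinite order on an open piece of $\Sigma$ around $p$ on which the hypotheses hold. Then $f=r^kf_k(y)+O(r^{k+1})$ there, with $k\geq2$ and $f_k\not\equiv0$. For this step only, move $p$ so that $f_k(p)\neq0$. By~\eqref{eq:ricci}, we have $\rho=r^{k-2}\rho_k(y)+O(r^{k-1})$, where $\rho_k$ is the trace-free part of
\[-\tfrac12k(k-1)\big(f_k+(\tr f_k)\,dr^2\big).\]
If the tensor in parentheses equals $\sigma g$, then $(n-1)\sigma=\tr f_k=\sigma$, so $f_k=0$. Thus $\rho_k(p)\neq0$. With $\nu=\tau^{-(n+1)/2}$, the left side of~\eqref{eq:main} is then at least $c\tau^{1-k}\nu$. The first two terms on the right are $O(\tau^{-k}\nu)$, because $2k-2\geq k$.

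To estimate the third term we first show that
\begin{equation}\label{eq:leading}
f_k(\ell,\ell)=0\quad\text{for }\ell\in\cL_p.
\end{equation}
The sign of $\rho$ gives $f_k(\ell,\ell)\leq0$. Suppose that the inequality is strict. Take chords tangent to $\{r=\sigma\}$ at $(\sigma,0)$, whose directions tend to $\ell$ as $\sigma\to0$. For these $T$ is comparable to $\sigma^{1/2}$, the integral of $f$ is at most $-c\sigma^{k+1/2}$, and $E=O(\sigma^{2k-1/2})$. This contradicts Lemma~\ref{lem:chord}, so~\eqref{eq:leading} holds.

Now let $x(\ell)=\sigma\leq\epsilon$, and suppose that $\gamma_\ell$ contains a chord. Along the chord $0\leq x\leq\sigma$, so $r+|y|^2\leq C\sigma$ and, by concavity of $x$, $|s|\leq C\sigma^{1/2}$. Thus $\ell$ and the velocities of the chord are within $C\sigma^{1/2}$ of $\cL_p$. With its index lowered,
\[\cC(v,v)=kr^{k-1}\big(dr(v)f_k(v,\cdot\,)-\tfrac12f_k(v,v)\,dr\big)+O(r^k).\]
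By~\eqref{eq:leading} this is $O(\sigma^{k-1/2})$ along the chord, so $E(\ell)\leq C\sigma^{2k+1/2}$. The third term in~\eqref{eq:main} is therefore at most
\[C\tau^{5/2}\int_0^\infty e^{-\tau\sigma}\sigma^{2k+1/2}\sigma^{(n-1)/2}\,d\sigma=O(\tau^{2-2k}\nu)=O(\tau^{-k}\nu).\]
We have obtained $\tau^{1-k}\leq C\tau^{-k}$ for all large $\tau$, which is absurd.

It follows that $f$, $U$, $Q$, and $\rho$ vanish to infinite order at $r=0$. We extend them by zero to $r<0$. They remain smooth, and they still satisfy~\eqref{eq:system} and~\eqref{eq:refined} once the coefficients are extended smoothly. Moreover
\[\mu(\tau)=m(\tau)+e^{-\epsilon\tau/2}\]
decays faster than every power of $\tau$.

\stepheader{Step 3: The linear error term.}
We use the norms $\|\cdot\|_s$ of Appendix~\ref{app:carleman}, with $s=-n-2$. Apply Lemma~\ref{lem:carleman} to $v=e^{-\tau x}\theta Q$ and $u=e^{-\tau x}\theta U$. By~\eqref{eq:system},
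\[\tau^{1/2}\|v\|_{s+1}+\tau\|u\|_{s+1}\leq C\big(\|v\|_{s+1}+\|u\|_{s+1}+\|e^{-\tau x}\theta\rho\|_{s+2}+e^{-\epsilon\tau}\big).\]
The first two terms on the right can be absorbed. The norm $\|\cdot\|_{-n}$ is bounded by a constant times the $L^1$ norm. Hence
\begin{equation}\label{eq:weak}
\|e^{-\tau x}\theta Q\|_{-n-1}+\|e^{-\tau x}\theta U\|_{-n-1}\leq C\mu(\tau).
\end{equation}

This loses powers of $\tau$, which we now regain. For a smooth $w$ vanishing for $r\leq0$, write $w\prec\tau^j$ if
\[\int\theta e^{-\tau x}c_\tau w=O(\tau^j\mu(\tau))\quad\text{for every family }c_\tau=O_\infty(1).\]
For systems this is meant componentwise. Let $L$ be a scalar operator of order $d$, and let $l$ be its top-order part evaluated on $dx$. Integration by parts gives
\[\int\theta e^{-\tau x}c_\tau Lw=\int\theta e^{-\tau x}\big(\tau^dl\,c_\tau+O_\infty(\tau^{d-1})\big)w+O(\tau^de^{-\epsilon\tau}).\]
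The last term is smaller than any power of $\tau$ times $\mu$. We obtain two rules.
\begin{itemize}
\item If $w\prec\tau^j$, then $Lw\prec\tau^{j+d}$.
\item If $l$ has no zeros on $K$, $w\prec\tau^j$, and $Lw\prec\tau^{j+d-1}$, then $w\prec\tau^{j-1}$.
\end{itemize}
The second rule applies to both $\Box$ and $\partial_r$.

By the definition of $m$ we have $\rho\prec1$, and by~\eqref{eq:weak} we have $Q,U\prec\tau^{n+1}$. If $Q,U\prec\tau^j$ with $j\geq1$, then~\eqref{eq:system} gives $\Box Q\prec\tau^{j+1}$ and $\partial_rU\prec\tau^j$, so $Q,U\prec\tau^{j-1}$. By induction $Q,U\prec1$. The transport equations then give first $U\prec\tau^{-1}$ and next $B\prec\tau^{-2}$. Using the wave equation in~\eqref{eq:refined} twice gives $[\Psi]\prec\tau^{-2}$. Thus $Z\prec\tau^{-2}$.

The first term on the right of~\eqref{eq:main} is therefore $O(\tau^{-2}\mu)$, and can be absorbed. Let
\[q(\tau)=\max_Ke^{-\tau x}\big(|f|+|\nabla f|+|\nabla^2f|\big)^2.\]
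Since $x\leq x(\ell)$ along $\gamma_\ell$, we have $e^{-\tau x(\ell)}E(\ell)\leq Cq(\tau)$. So~\eqref{eq:main} becomes
\begin{equation}\label{eq:quadratic}
\mu(\tau)\leq C\tau^{7/2}q(\tau)+Ce^{-\epsilon\tau/2}.
\end{equation}

\stepheader{Step 4: The quadratic error term.}
Let $\chi$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $0\leq\sigma\leq\epsilon$ put $G=\chi(\tau(x-\sigma))\theta f$. The derivatives of order $j$ of $\chi(\tau(x-\sigma))e^{\tau(x-\sigma)}$ are $O(\tau^j)$. Since $f=L_0U$, we get from~\eqref{eq:weak} the first of the following bounds in ordinary Sobolev spaces:
\[\|G\|_{H^{-n-1}}\leq C\tau^{2n+2}e^{\tau\sigma}\mu(\tau),\qquad\|G\|_{H^N}\leq C_N\tau^N.\]
The second holds because $\theta f$ is smooth. Fix $N$ so that $(N-3n-3)/4>2+n/2$. Interpolation and the Sobolev inequality give, for some constant $A$,
\[\|G\|_{C^2}\leq\tau^A\big(e^{\tau\sigma}\mu(\tau)\big)^{3/4}.\]
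This bounds $f$ and its first two derivatives where $x=\sigma$. Replace $\tau$ by $2\tau/3$ and square. The exponential factor becomes $e^{\tau\sigma}$, so
\[q(\tau)\leq C\tau^{2A}\mu(2\tau/3)^{3/2}+Ce^{-\epsilon\tau}.\]
Insert this in~\eqref{eq:quadratic} and note that $e^{-\epsilon\tau/2}\leq\mu(2\tau/3)^{3/2}$. After increasing $A$ we have, for all large $\tau$,
\begin{equation}\label{eq:recursion}
\mu(\tau)\leq\tau^A\mu(2\tau/3)^{3/2}.
\end{equation}

\stepheader{Step 5: Conclusion.}
Let $\tau_j=(3/2)^j\tau_0$. Iterating~\eqref{eq:recursion} gives
\[\frac{\log\mu(\tau_j)}{\tau_j}\leq\frac{\log\mu(\tau_0)}{\tau_0}+A\sum_{i=1}^\infty\frac{\log\tau_i}{\tau_i}\leq\frac{\log\mu(\tau_0)+CA\log\tau_0}{\tau_0},\]
where $C$ is an absolute constant. By Step 2 the right side is negative if $\tau_0$ is large. Hence $\mu(\tau_j)\leq e^{-c\tau_j}$ for some $c\in(0,\epsilon)$.

Let $\varphi$ be a test function supported where $x<c/2$. By~\eqref{eq:weak},
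\[\Big|\int\varphi\,\theta U\Big|\leq C\mu(\tau_j)\|e^{\tau_jx}\varphi\|_{n+1}\longrightarrow0.\]
So $U=0$ where $x<c/2$, and in the same way $Q=0$ there. Thus $g=g'$ and $\Psi=\Psi'$ near $p$.
\end{proof}

\section{Lightlike scattering rigidity}\label{sec:global}
We now pass from a neighborhood of the boundary to a region of finite depth. The data is the unbroken lightlike scattering data considered in~\cite{Larsson}, of which we need only the directions.

\begin{defn}
A \emph{convexly foliated region} in $M$ is a set $W=\{\varrho<1\}$, where $\varrho\colon M\to\R$ is smooth and
\begin{itemize}
\item the set $\{\varrho\leq1\}$ is compact,
\item on $W$ the gradient of $\varrho$ is nonzero and spacelike, and $\nabla^2\varrho(\ell,\ell)<0$ for all lightlike $\ell\in\ker d\varrho$,
\item the set $\Sigma=W\cap\partial M$ is timelike and strictly null-convex.
\end{itemize}
Let $\iota\colon\Sigma\to\Sigma'$ identify the Cauchy data. We say that $M'$ \emph{reproduces the lightlike scattering data} of $W$ if, for each chord in $W$ with initial velocity $\xi$ and final velocity $\eta$, there is a chord of $M'$ with initial direction $I\xi$ and final direction $I\eta$. We call the second chord the \emph{counterpart} of the first.
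\end{defn}

\begin{lem}\label{lem:escape}
Let $\ell$ be a lightlike vector at an interior point of $W$ with $d\varrho(\ell)\leq0$. Then $\varrho$ is strictly decreasing along the geodesic starting with $\ell$, and this geodesic reaches $\Sigma$ transversely.
\end{lem}
\begin{proof}
Every critical point of $\varrho$ along a lightlike geodesic in $W$ is a nondegenerate maximum, which gives the first claim. If the geodesic never reached the boundary, it would stay in a compact subset of $W$. Its directions would then accumulate on a lightlike geodesic along which $\varrho$ is constant, and this is impossible. Strict null-convexity excludes a tangential arrival from the interior.
\end{proof}

\begin{thm}\label{thm:global}
Let $(M,g,\Psi)$ and $(M',g',\Psi')$ be spacetimes of dimension $n\geq3$. Let $W\subseteq M$ be a convexly foliated region, and let $\iota$ identify the Cauchy data on $\Sigma=W\cap\partial M$. Suppose that
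\begin{itemize}
\item $D(\ell,\ell)=0$ for all lightlike $\ell$ in $W$,
\item $D'(\ell,\ell)\geq0$ for all lightlike $\ell$ in $M'$, and
\item $M'$ reproduces the lightlike scattering data of $W$.
\end{itemize}
Then $\iota$ extends to a unique isometric embedding $W\to M'$, and this embedding carries $\Psi$ to $\Psi'$.

In particular, a convexly foliated region of a smooth Einstein spacetime is determined by its Cauchy data and lightlike scattering data among all spacetimes satisfying the null energy condition.
\end{thm}

\begin{proof}
The first two assumptions imply the curvature hypothesis of Theorem~\ref{thm:local} for every choice of $I$. For $c\leq1$ let $W_c=\{\varrho<c\}$. Call a map $\phi\colon W_c\to M'$ \emph{admissible} if it is a local isometry which carries $\Psi$ to $\Psi'$, sends interior points to interior points, and equals $\iota$ on the boundary. Such a map has $d\phi=I$ on the boundary, so it is unique by Lemma~\ref{lem:escape}. As $W_c$ is empty for small $c$, there is a largest $c\leq1$ for which an admissible $\phi$ exists.

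Suppose that $c<1$. In the first three steps we construct, near each $p$ with $\varrho(p)=c$, an isometry $\phi_p$ which carries $\Psi$ to $\Psi'$ and agrees with $\phi$ on $W_c$.

\stepheader{Step 1: Boundary points.}
Let $p\in\Sigma$. A chord near $p$ is almost tangent to $\Sigma$, so its counterpart stays near $\iota(p)$ by strict null-convexity. Short geodesics are determined by their endpoints, so $M'$ has no time advance near $p$. Theorem~\ref{thm:local} gives an isometry $\phi_p=\hat\iota$.

At an interior point $q\in W_c$ near $p$, choose a lightlike $\ell\in\ker dr$, with its sign such that $d\varrho(\ell)\leq0$. Its geodesic stays in $W_c$ and reaches $\Sigma$ near $p$. Both $\phi$ and $\phi_p$ send it to the geodesic with the same final velocity. Hence $\phi(q)=\phi_p(q)$.

\stepheader{Step 2: $\phi$ extends to interior points of the level set.}
Let $p$ be an interior point. By Lemma~\ref{lem:escape} there is a chord $\gamma$ tangent to the level set at $p=\gamma(0)$ and otherwise contained in $W_c$. Its counterpart $\gamma'$ agrees with $\phi\circ\gamma$ for negative parameters, and is therefore defined at $0$. Let $p'=\gamma'(0)$. As $d\phi$ commutes with parallel transport, it has a limit along $\gamma$ as the parameter increases to $0$.

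Take coordinates near $p$ in which $W_c$ is a half-space, and take a smooth orthonormal frame $e$ near $p$. The map $q\mapsto d\phi(e(q))$ into the frame bundle of $M'$ pulls back the solder and connection forms to those of $e$. Along straight segments it therefore solves an ordinary differential equation whose coefficients are smooth on a full neighborhood of $p$. We solve this equation along the segments from $\gamma(s)$, for some $s<0$ close to $0$. The initial frames lie in a compact set as $s\to0$, so the solutions exist on a ball of fixed radius. This extends $\phi$ smoothly to the closure of $W_c$ near $p$, with isometric differential and with $\phi(p)=p'$.

Suppose that $p'\in\partial M'$. Then $p'$ is the final point of $\gamma'$, where $\gamma'$ points transversely out of $M'$. Since $\dot\gamma(0)$ is tangent to the level set, $\phi$ would send some points of the level set outside $M'$. This is impossible, as their images are limits of points of $M'$. So $p'$ is an interior point.

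\stepheader{Step 3: $\phi$ extends across the level set.}
With $p$ as in Step 2, let $N=\{\varrho\geq c\}$ near $p$. Let $N'$ be the side of the hypersurface $\phi(\partial N)$ near $p'$ into which $d\phi(\nabla\varrho)$ points. The boundaries of $N$ and $N'$ are strictly null-convex, and $\phi$ identifies their Cauchy data.

Let $\alpha$ be a short chord of $N$ from $q_0$ to $q_1$. By Lemma~\ref{lem:escape} it extends to a chord $\beta$ in $W$. The counterpart of $\beta$ follows $\phi\circ\beta$ up to $\phi(q_0)$. It then runs along a short chord of $N'$, and leaves $N'$ at some $\phi(q)$ with velocity $d\phi(\ell)$, where $d\varrho(\ell)\leq0$. After that it follows the image under $\phi$ of the geodesic starting with $\ell$, until that geodesic reaches $\Sigma$.

By the definition of a counterpart, the geodesic starting with $\ell$ has the same final point and direction as $\beta$. Tracing both backwards until they first meet $\{\varrho=c\}$ gives $q=q_1$. Thus $\phi(q_0)$ and $\phi(q_1)$ are joined by a short lightlike geodesic, and $N'$ has no time advance near $p$.

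By Theorem~\ref{thm:local}, the map defined by the normal exponential maps of $\partial N$ and $\partial N'$ is an isometry on $N$ near $p$. On the other side of $\partial N$ this map equals $\phi$. It is the required $\phi_p$.

\stepheader{Step 4: Conclusion.}
Use balls of an auxiliary Riemannian metric. Choose $\epsilon_p$ so that $\phi_p$ is defined on $B(p,3\epsilon_p)$, and so that this ball misses $\partial M$ when $p$ is an interior point. If $B(p,\epsilon_p)$ meets $B(q,\epsilon_q)$ and $\epsilon_q\leq\epsilon_p$, then $\phi_p$ and $\phi_q$ are both defined on the connected set $B(q,\epsilon_q)$. They have the same value and differential at $q$: these are given by $\iota$ and $I$ if $q\in\Sigma$, and by limits from $W_c$ otherwise. Hence they agree on that ball.

The maps $\phi$ and $\phi_p|_{B(p,\epsilon_p)}$ therefore fit together. By compactness they give an admissible map on $W_{c'}$ for some $c'>c$. This contradiction shows that $c=1$.

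It remains to show that $\phi$ is injective, and it suffices to consider interior points. Suppose that $\phi(p)=\phi(q)$. Choose a lightlike $\ell\in\ker d\varrho_p$, and let $\tilde\ell\in T_qM$ have the same image under $d\phi$. After changing signs we may assume that $d\varrho(\tilde\ell)\leq0$. By Lemma~\ref{lem:escape} the geodesics starting with $\ell$ and $\tilde\ell$ both reach $\Sigma$ within $W$. They have the same image, so they reach it at the same parameter and with the same velocity. Hence $p=q$.
\end{proof}

\begin{example}
Consider the part $3m<R\leq R_0$ of the Schwarzschild spacetime of mass $m>0$. A light ray with angular momentum $J$ satisfies $\ddot R=J^2(R-3m)/R^4$. Fix $R_1\in(3m,R_0)$. For small $\delta>0$ the function
\[\varrho=\frac{R_0-R+\delta\sqrt{1+t^2}}{R_0-R_1}\]
defines a convexly foliated region. These regions exhaust $\{R_1<R\leq R_0\}$ as $\delta\to0$, and the embeddings given by Theorem~\ref{thm:global} are compatible by uniqueness. So a spacetime which satisfies the null energy condition, and has the Cauchy data and lightlike scattering data of Schwarzschild on $R=R_0$, contains the whole region $3m<R\leq R_0$.

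The convexity conditions involve only one derivative of the metric. The conclusion for $R_1<R\leq R_0$ therefore also holds for every smooth vacuum metric, however it depends on time, which is uniformly $C^1$-close to Schwarzschild on $R_1\leq R\leq R_0$.
\end{example}

\appendix
\section{Carleman estimates}\label{app:carleman}
We use the coordinates $(r,y)$ and the function $x=r-\lambda r^2+\delta|y|^2$ of Section~\ref{sec:local}. Let $\Lambda=(\tau^2-\Delta)^{1/2}$, where $\Delta$ is the coordinate Laplacian, and let $\|v\|_s=\|\Lambda^sv\|_{L^2}$.

We recall H\"ormander's estimate~\cite[Theorem 28.2.3]{Hormander} for the scalar wave operator. Let $\varphi$ be smooth with $d\varphi(p)\neq0$. Suppose that at $p$
\begin{equation}\label{eq:pseudoconvex}
\nabla^2\varphi(\xi,\xi)+\sigma^2\nabla^2\varphi(\nabla\varphi,\nabla\varphi)>0
\end{equation}
whenever $\xi$ and $\sigma$ are real and $\zeta=\xi+i\sigma\nabla\varphi$ is nonzero with $g(\zeta,\zeta)=0$. Then
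\[\tau^{1/2}\|v\|_1\leq C\|e^{\tau\varphi}\Box(e^{-\tau\varphi}v)\|_0\]
for all large $\tau$ and all smooth $v$ supported in a fixed neighborhood of $p$.

\begin{lem}\label{lem:carleman}
Let the boundary be strictly null-convex at $p$. There are $\lambda,\delta>0$ and a neighborhood $V$ of $p$ in which $\nabla^2x(\ell,\ell)<0$ for lightlike $\ell$, and such that for each $s\in\R$
\[\tau^{1/2}\|v\|_{s+1}\leq C\|e^{-\tau x}\Box(e^{\tau x}v)\|_s,\qquad
\tau\|v\|_s\leq C\|e^{-\tau x}\partial_r(e^{\tau x}v)\|_s\]
for all $v\in C_c^\infty(V)$ and all large $\tau$.
\end{lem}
\begin{proof}
For $\varphi=-x$, the left side of~\eqref{eq:pseudoconvex} is
\[-\nabla^2r(\xi,\xi)+2\lambda\big(dr(\xi)^2+\sigma^2\big)-2\delta|dy(\xi)|^2.\]
Restrict this to the compact set where $g(\zeta,\zeta)=0$ and $|\xi|^2+\sigma^2=1$. Where the middle term vanishes, $\xi$ is lightlike and tangent to the boundary, so the first term is positive. Hence~\eqref{eq:pseudoconvex} holds if $\lambda$ is large and $\delta$ is small. The case $\sigma=0$ gives the concavity of $x$, and H\"ormander's estimate gives the first inequality for $s=0$. The second inequality for $s=0$ follows by pairing $\partial_rv+\tau(\partial_rx)v$ with $v$, since $\partial_rx\geq1/2$ near $p$.

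For general $s$, shrink $V$ and take a cutoff $\chi$ which equals $1$ near $\overline V$ and is supported where these inequalities hold. Apply them to $\chi\Lambda^sv$, and use the pseudodifferential calculus in which $\tau$ has order one. On functions supported in $V$ the operator $(1-\chi)\Lambda^s$ has order $-\infty$. The commutators of $\chi\Lambda^s$ with the two conjugated operators have orders $s+1$ and $s$. The resulting errors are bounded by $C\|v\|_{s+1}$ and $C\|v\|_s$, respectively, and are absorbed for large $\tau$.
\end{proof}

\end{document}
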